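\documentclass{amsart}

\usepackage[normalem]{ulem}
\usepackage{mathrsfs,amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{lem}{Lemma}[section]
\newtheorem{thrm}[lem]{Theorem}
\newtheorem{prop}[lem]{Proposition}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}

\renewcommand{\Re}{\operatorname{Re}}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\dist}{dist}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Schwartz}{\mathscr{S}}
\newcommand{\p}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\ul}{\underline}
\newcommand{\one}{\mathbf 1}
\newcommand{\form}[1]{\langle #1\rangle}
\newcommand{\qtq}[1]{\quad\text{#1}\quad}
\newcommand{\step}[1]{\smallskip\noindent\uline{#1}}

\numberwithin{equation}{section}
\allowdisplaybreaks

\title{Endpoint well-posedness for the NLS/mKdV hierarchy on the line}
\author{Claude}
\date{Autonomous unpublished manuscript}

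\begin{document}

\begin{abstract}
We find the exact logarithmic threshold for well-posedness of the cubic nonlinear Schr\"odinger and complex modified Korteweg--de Vries equations on the line. Let $H^{-\frac12,\gamma}$ denote the scaling-critical Sobolev space with the additional weight $\log^\gamma|\xi|$. Both equations, and all higher flows of their hierarchy (focusing or defocusing), are globally well-posed in this space when $\gamma\geq\frac12$. They exhibit instantaneous norm inflation when $0\leq\gamma<\frac12$. We also extend global well-posedness in $H^s$, $s>-\frac12$, from NLS and mKdV to the whole hierarchy.

For real-valued data no logarithm is needed: the odd flows are globally well-posed in $H^{-\frac12}$ and in the critical Besov spaces. The real mKdV equation is well-posed in $H^s$ if and only if $s\geq-\frac12$.

The well-posedness proof uses neither local smoothing nor commuting flows. Two solutions are compared through an entire function of the spectral parameter, to which we apply Liouville's theorem.
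\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This paper concerns the initial-value problem on the line for the cubic nonlinear Schr\"odinger equation
\begin{equation}\label{NLS}\tag{NLS}
i\frac{d}{dt}q=-q''\pm2|q|^2q
\end{equation}
and the complex modified Korteweg--de Vries equation
\begin{equation}\label{mKdV}\tag{mKdV}
\frac{d}{dt}q=-q'''\pm6|q|^2q'.
\end{equation}
Upper signs always refer to the defocusing case and lower signs to the focusing case. We write $r:=\pm\bar q$.

These are the cases $m=2$ and $m=3$ of the AKNS--ZS hierarchy \cite{AKNS,ZS} of completely integrable equations
\begin{equation}\label{H}\tag{H$_m$}
i\frac{d}{dt}q=(i\p)^mq+\mathcal N_m(q),\qquad m\geq2,
\end{equation}
whose definition is recalled in Section~\ref{S:2}. When $m$ is odd, real data give rise to real solutions. Each equation is invariant under
\begin{equation}\label{scaling}
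q(t,x)\mapsto\lambda q(\lambda^mt,\lambda x),
\end{equation}
so the critical Sobolev regularity is $s=-\frac12$.

Following \cite{HKV}, we call \eqref{H} \emph{globally well-posed} in a space $Z$ if its solution map on Schwartz space extends to a jointly continuous map $\Phi\colon\R\times Z\to Z$. Schwartz functions are dense in all our spaces, so the extension is unique. We say that \emph{instantaneous norm inflation} occurs in $Z$ if there are Schwartz solutions $q_n$ and times $t_n\to0$ with
\[
\|q_n(0)\|_Z\to0\qtq{and}\|q_n(t_n)\|_Z\to\infty.
\]

Harrop-Griffiths, Killip, and Vi\c san \cite{HKV} proved that \eqref{NLS} and \eqref{mKdV} are globally well-posed in $H^s(\R)$ for $s>-\frac12$. Extending \cite{CCT,Kishimoto,Oh}, they also showed that every flow \eqref{H} exhibits norm inflation for $s\leq-\frac12$. The transition therefore takes place within a finer scale, which we measure by
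\[
\|q\|_{H^{-\frac12,\gamma}}^2:=\int\frac{\log^{2\gamma}(4+\xi^2)}{\sqrt{4+\xi^2}}\,|\hat q(\xi)|^2\,d\xi.
\]
Each of these spaces contains $H^s$ for every $s>-\frac12$. Our first theorem locates the transition and includes the endpoint.

\begin{thrm}[The threshold for complex data]\label{T:complex}
Fix $m\geq2$ and either choice of sign.
\begin{itemize}
\item[(i)] The equation \eqref{H} is globally well-posed in $H^{-\frac12,\gamma}(\R)$ for every $\gamma\geq\frac12$, and in $H^s(\R)$ for every $s>-\frac12$.
\item[(ii)] If $0\leq\gamma<\frac12$, then instantaneous norm inflation occurs in $H^{-\frac12,\gamma}(\R)$.
\end{itemize}
\end{thrm}

The examples behind part (ii) are complex-valued. For real data, well-posedness holds at the critical regularity itself. Below, $B^{-1/2}_{2,\infty}$ stands for the closure of Schwartz space in that Besov norm.

\begin{thrm}[The threshold for real data]\label{T:real}
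Fix an odd $m\geq3$ and either choice of sign, and consider real-valued solutions.
\begin{itemize}
\item[(i)] The equation \eqref{H} is globally well-posed in $B^{-1/2}_{2,p}(\R)$ for every $1\leq p\leq\infty$, and so in particular in $H^{-\frac12}(\R)$.
\item[(ii)] The real \eqref{mKdV} is globally well-posed in $H^s(\R)$ if and only if $s\geq-\frac12$.
\end{itemize}
\end{thrm}

Neither theorem has a smallness hypothesis. The case $p=\infty$ of Theorem~\ref{T:real} provides a global solution for every real initial datum in $L^1(\R)$.

Let us place these results in context. A priori bounds in $H^s$ for all $s>-\frac12$ are due to Koch and Tataru \cite{KT} and, in the low-regularity range, to Killip, Vi\c san, and Zhang \cite{KVZ}. The latter paper also gives a priori bounds in certain norms that are only logarithmically stronger than the critical one. In the opposite direction, Kishimoto \cite[Appendix~B]{Kishimoto} proved norm inflation for \eqref{NLS} when $\gamma<\frac14$ and pointed out the gap that remained. We know of no earlier well-posedness result in $H^{-\frac12,\gamma}$ for any $\gamma$. The endpoint space $H^{-\frac12,\frac12}$ has appeared before: by \cite[Lemma~4.1]{KVZ}, it consists of exactly those $q$ for which $(1-\p)^{-1/2}q(1+\p)^{-1/2}$ is Hilbert--Schmidt.

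For the real focusing mKdV equation, \cite[Proposition~A.3]{HKV} shows norm inflation when $s<-\frac12$. It also shows that the flow is unbounded on certain bounded subsets of $H^{-\frac12}$. This is consistent with Theorem~\ref{T:real}, because the data used there have no convergent subsequence. The defocusing real equation is not covered by those examples, and we treat it in Proposition~\ref{P:real ill}.

Less was known about the higher flows. Adams \cite{Adams} proved global well-posedness of the even flows in $H^s$ for $s\geq\frac{m-2}4$, and Gr\"unrock \cite{Grunrock} treated the real odd flows at positive regularities that grow with $m$. Klaus, Koch, and Liu \cite{KKL} proved that the KdV hierarchy is well-posed in $H^{-1}$. Their work, like \cite{HKV}, combines local smoothing with the method of commuting flows from \cite{KV}. Our argument uses neither tool, and correspondingly it does not recover the smoothing estimates of \cite{HKV}.

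\subsection{Outline of the proof}

Fix a point $x$ and a time $t$. The Lax pair provides a matrix $T(\kappa)$ that propagates eigenfunctions from time $0$ to time $t$, and $T$ is an entire function of the spectral parameter $\kappa$. On the half-plane $\Re\kappa>0$ it factors as
\[
T(\kappa)=\Psi(\kappa;t)\,e^{t\theta(\kappa)\sigma}\,\Psi(\kappa;0)^{-1},
\]
where $\Psi$ is the matrix of Jost solutions, $\theta$ is a monomial, and $\sigma=\diag(1,-1)$.

Now take two sequences of Schwartz solutions whose initial data have the same limit. In the quotient $T\tilde T^{-1}$ of their propagators, the initial Jost matrices and the exponentials cancel in the limit. What remains is $\Psi(t)\tilde\Psi(t)^{-1}$, which must therefore be entire. If it is bounded, it is constant, and the two limiting solutions agree.

For rough data we have no pointwise control of $\Psi$ near the imaginary axis, and in the focusing case $\Psi$ has poles. However, $\log|\Psi|$ is dominated by a non-negative superharmonic function. Its average over a half-disk is thus controlled by its size at a single real value of $\kappa$. For an entire function, such averages are enough. The same comparison, made at points $x$ that tend to infinity, gives tightness.

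This reduces matters to estimates for the Jost solutions at real $\kappa$. The difficulty at the endpoint is that $\p^{-1}q$ is unbounded. We remove the high frequencies of $q$ by a product of gauge transformations, one for each dyadic scale. The remainder is quadratic and integrable, and for real data its most dangerous part vanishes.

Several ingredients have precedents. Liouville's theorem is the classical route to uniqueness in inverse scattering \cite{BC}. Weyl functions and their analytic structure underlie the construction of non-decaying NLS flows in \cite{KWXZ}. In the defocusing case, our non-negative conserved density appears in \cite{Klaus}. The gauge is modeled on Tao's renormalization of wave maps \cite{Tao}.

Norm inflation arises as follows. A wave packet of size $\eps$ in $\dot H^{-\frac12}$ rotates the phase of anything it passes by an angle of order $\eps^2$. We place such a packet on top of a logarithmic peak of $\p^{-1}q$. Once the packet has left, one side of the peak has been rotated relative to the other, and $q$ has acquired a non-zero mean. That a non-zero mean forces a large norm is the observation behind \cite[Appendix~A]{HKV}.

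Section~\ref{S:2} fixes notation. Section~\ref{S:3} contains the estimates for the Jost solutions, and Section~\ref{S:4} gives the a priori bounds and the Liouville argument. Well-posedness is proved in Section~\ref{S:5} and ill-posedness in Appendix~\ref{S:A}.

\section{Some notation and preliminary estimates}\label{S:2}

We use the unitary Fourier transform and write $\|\cdot\|_p$ for the norm of $L^p(\R)$. The operator norm of a $2\times2$ matrix $M$ is denoted $|M|$. If $\det M=1$, then $|M^{-1}|=|M|\geq1$. Implicit constants may depend on $m$ and on the function space.

\subsection{Function spaces}
For $k\in\Z$, let $q_{\leq k}=P_{\leq k}q$ be a smooth Littlewood--Paley projection to $|\xi|\lesssim2^k$, defined by dilating a fixed real even symbol. Set $q_k:=q_{\leq k}-q_{\leq k-1}$ and
\[
c_k(q):=\biggl(\int\frac{2^{k+1}|\hat q(\xi)|^2}{2^{2k+2}+\xi^2}\,d\xi\biggr)^{\frac12},
\qquad d_j(q):=\sum_{k\geq j}2^{(j-k)/12}c_k(q).
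\]
By Bernstein's inequality, uniformly for $2\leq p\leq\infty$,
\begin{equation}\label{Bernstein}
\|q_{\leq k}\|_2+\|q_k\|_2\lesssim2^{k/2}c_k\qtq{and}\|\p^{-1}q_k\|_p\lesssim2^{-k/p}c_k.
\end{equation}

Each space $Z$ of negative regularity in our well-posedness results satisfies
\[
\|q\|_Z\approx\|w_kc_k(q)\|_{\ell^p}
\]
for a non-decreasing weight $w$. Here and below, sequence norms are taken over $k\geq0$. There are two settings, and each comes with a base norm $\|q\|_*\lesssim\|q\|_Z$.
\begin{itemize}
\item \emph{The complex setting.} Here $p=2$. Either $Z=H^{-\frac12,\gamma}$ with $\gamma\geq\frac12$ and $w_k=(k+1)^\gamma$, or $Z=H^s$ with $-\frac12<s<0$ and $w_k=2^{(s+\frac12)k}$. We put $\|q\|_*:=\|\sqrt{k+1}\,c_k\|_{\ell^2}$.
\item \emph{The real setting.} Here $m$ is odd, $q$ is real, $Z=B^{-1/2}_{2,p}$, and $w_k=1$. We put $\|q\|_*:=\|c_k\|_{\ell^\infty}$.
\end{itemize}
In both settings,
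\begin{equation}\label{tail}
\|q-q_{\leq K}\|_Z\lesssim\|\one_{k\geq K}w_kc_k(q)\|_{\ell^p},
\end{equation}
and the right-hand side tends to zero as $K\to\infty$, uniformly on compact subsets of $Z$. The scaling \eqref{scaling} with $\lambda=2^{-K}$ is an isomorphism of $Z$ that replaces $c_k$ by $c_{k+K}$. Hence any $q\in Z$ can be rescaled to make $\|q\|_*$ as small as we wish.

\subsection{The hierarchy}
For a scalar function $f$ and a vector $\psi\in\C^2$, we write
\[
\ul f:=\begin{bmatrix}0&f\\ \pm\bar f&0\end{bmatrix},\qquad\sigma:=\diag(1,-1),\qquad J:=\diag(1,\mp1),
\]
and $\form\psi:=\psi^*J\psi=|\psi_1|^2\mp|\psi_2|^2$. Since $J\ul f$ is skew-Hermitian, $e^{\ul f}$ preserves $\form\cdot$. The \emph{degree} of a monomial in $q$, $r$, and their derivatives is its number of factors. Its \emph{weight} is the degree plus the number of derivatives.

We recall the standard construction of the flows; see \cite{AKNS,FT}. There is a unique formal series $S=\sum_{l\geq0}\kappa^{-l}S_l$ with
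\[
S_0=\sigma,\qquad S'=[\kappa\sigma+\ul q,S],\qquad S^2=I.
\]
Each $S_l$ is traceless and its entries are differential polynomials of weight $l$. Define
\[
\theta(\kappa):=-\tfrac i2(2i\kappa)^m\qtq{and}B(\kappa):=\theta(1)\sum_{l=0}^m\kappa^{m-l}S_l.
\]
Then \eqref{H} is the equation $\p_t\ul q=\theta(1)[\sigma,S_{m+1}]$. It is the compatibility condition for
\begin{equation}\label{Lax}
\p_x\psi=(\kappa\sigma+\ul q)\psi,\qquad\p_t\psi=B(\kappa)\psi.
\end{equation}
The matrix $B$ is polynomial in $\kappa$, reduces to $\theta\sigma$ when $q=0$, and obeys
\begin{equation}\label{B symmetry}
B(-\bar\kappa)^*J+JB(\kappa)=0.
\end{equation}

We take the following classical facts as given.
\begin{itemize}
\item[(F1)] Every Schwartz datum has a unique solution $q\in C^\infty(\R;\Schwartz)$. For \eqref{NLS} and \eqref{mKdV}, see \cite{Kato,Tsutsumi}. For the general flow, this follows from inverse scattering \cite{BC85,Zhou89,Zhou98}; see \cite{Adams,Grunrock,KPV} for PDE approaches.
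\item[(F2)] For each $l\geq0$, the quantity $\int\xi^l|\hat q|^2\,d\xi+\int p_l\,dx$ is conserved, where $p_l$ is a sum of monomials of weight $l+2$ and degree at least four; see \cite{FT}.
\item[(F3)] The function $\p_t|q|^2$ is a constant multiple of $\p_x(S_{m+1})_{11}$. Thus the contribution of $\mathcal N_m$ to $\p_t|q|^2$ is the derivative of a sum of monomials of weight $m+1$ and degree at least four.
\end{itemize}
Facts (F2) and (F3) are needed only in the appendix.

\section{The Jost solutions}\label{S:3}

Let $q\in\Schwartz$ and $\Re\kappa>0$. The Jost solutions $\mu(\kappa;x)$ and $\nu(\kappa;x)$ are defined by
\[
\mu'=(\kappa\sigma-\kappa+\ul q)\mu,\quad\mu(-\infty)=e_1,\qquad
\nu'=(\kappa\sigma+\kappa+\ul q)\nu,\quad\nu(+\infty)=e_2.
\]
They solve Volterra equations and are holomorphic in $\kappa$. The Wronskian $a(\kappa):=\det(\mu,\nu)$ does not depend on $x$, and $\mu(+\infty)=a\,e_1$. Where $a\neq0$, we form the matrix
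\[
\Psi:=(\mu,\nu/a),\qtq{so that}\det\Psi=1.
\]
The vector $(\nu_2(-x),\nu_1(-x))$ is the solution $\mu$ for the potential $-r(-x)$. Estimates for $\mu$ therefore transfer to $\nu$.

A direct computation gives
\begin{equation}\label{monotone}
\p_x\form\mu=\pm4\Re\kappa\,|\mu_2|^2.
\end{equation}
In particular, $\form\mu>0$. For real $\kappa>0$, we define
\[
\rho:=\frac{2\kappa|\mu_2|^2}{\form\mu},\qquad\omega:=\frac{\bar\mu_1\mu_2}{\form\mu},\qquad Y:=(2\kappa+\p)^{-1}r.
\]
Note that $\sqrt{2\kappa}\,\|Y\|_2=c_j$ when $\kappa=2^j$. By \eqref{monotone},
\begin{equation}\label{alpha}
F(x):=\int_{-\infty}^x\rho=\pm\tfrac12\log\form{\mu(x)}\qtq{and}\alpha(\kappa):=\int_\R\rho=\pm\log|a(\kappa)|.
\end{equation}

Our first lemma is the only quantitative information we need at non-real $\kappa$.

\begin{lem}[Logarithmic integrability]\label{L:log}
For $q\in\Schwartz$, $x\in\R$, and $N>0$,
\[
\frac1{N^2}\iint_{|\kappa|<N,\ \Re\kappa>0}\log|\Psi(\kappa;x)|\lesssim1+\alpha(N)+\log^+|\mu(N;x)|+\log^+|\nu(N;x)|,
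\]
where the integral is with respect to area.
\end{lem}

\begin{proof}
In the defocusing case, \eqref{monotone} gives $|\mu_1|^2\geq1+|\mu_2|^2$, and likewise $|\nu_2|^2\geq1+|\nu_1|^2$. Hence $|a|\geq1$ and $|\Psi|\leq2|\mu_1\nu_2|$. We set $U:=\log|\mu_1\nu_2|$. In the focusing case, \eqref{monotone} gives $|\mu|,|\nu|,|a|\leq1$, so that $|\Psi|\leq2/|a|$. We set $U:=-\log|a|$.

In both cases $U$ is non-negative and superharmonic on $\Re\kappa>0$, and $\log|\Psi|\leq\log2+U$. The map $\kappa\mapsto\frac{\kappa-N}{\kappa+N}$ sends the half-plane onto the unit disk, and its Jacobian is at least $(2N)^{-2}$ on the half-disk in question. The mean value inequality on the unit disk therefore bounds the integral of $U$ over the half-disk by $4\pi N^2U(N)$.
\end{proof}

We turn to real $\kappa$. Define
\[
X_k:=\ul{\p^{-1}q_k},\qquad h_j:=\sum_{k>j}|X_k|,\qquad f_k:=|X_k|\bigl(|q_{\leq k}|+|q_k|\bigr).
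\]
By \eqref{Bernstein}, we have $\|f_k\|_1\lesssim c_k^2$, and there is a constant $C_0$ with $2\|X_k\|_\infty\leq C_0c_k$. The nonlinear errors will be measured by
\begin{equation}\label{beta}
\beta_j:=d_j^2+\sum_{k>j}c_k^2\exp\Bigl(C_0\sum_{j<l<k}c_l\Bigr).
\end{equation}
\emph{In the real setting, the sum is omitted and $\beta_j:=d_j^2$.}

\begin{prop}[Estimates for real $\kappa$]\label{P:Jost}
There exists $\delta_0>0$ with the following property. Suppose $q\in\Schwartz$ and $j\in\Z$ satisfy $\sup_{k\geq j}c_k\leq\delta_0$ and $\beta_j\leq\delta_0$. Then for $2^j\leq\kappa\leq2^{j+1}$,
\begin{gather}
|\mu-e_1|+|\nu-e_2|\lesssim h_je^{h_j}+\beta_j^{1/2}\quad\text{pointwise},\label{pointwise}\\
\kappa\|\omega-Y\|_1+\kappa^{\frac12}\|\omega-Y\|_2+\bigl\|\sqrt\rho-\sqrt{2\kappa}\,|Y|\bigr\|_2\lesssim\beta_j.\label{main est}
\end{gather}
If in addition $\|h_j\|_\infty\leq1$, then
\begin{equation}\label{refined}
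\bigl\|\sqrt\rho-\sqrt{2\kappa}\,|Y|\bigr\|_2\lesssim\beta_j^{3/2}+\int h_j\sum_{k>j}f_k\,dx.
\end{equation}
\end{prop}

\begin{proof}
We abbreviate $h=h_j$ and $\beta=\beta_j$.

\step{Step 1: Exponential integrability.}
By \eqref{Bernstein}, $\|h\|_p\lesssim p\,\delta_0\kappa^{-1/p}$ uniformly for $2\leq p<\infty$. For $\delta_0$ small, it follows that
\begin{equation}\label{exp}
\|e^{8h}-1\|_2\leq\sum_{l\geq1}\frac{8^l}{l!}\|h\|_{2l}^l\lesssim\kappa^{-\frac12}.
\end{equation}
Suppose $g\geq0$ satisfies
\begin{equation}\label{g hyp}
\|g\|_p\lesssim\kappa^{-1/p}\beta^{1/2}\qtq{for}2\leq p\leq12.
\end{equation}
Then by \eqref{exp},
\begin{equation}\label{g bound}
\int g^pe^{8h}\,dx\leq\|g\|_p^p+\|g\|_{2p}^p\|e^{8h}-1\|_2\lesssim\kappa^{-1}\beta^{p/2}\qtq{for}2\leq p\leq6.
\end{equation}
The definition of $d_j$ and \eqref{Bernstein} show that $g=h$ satisfies \eqref{g hyp}.

\step{Step 2: The gauge transformation.}
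Let $G_j:=I$ and $G_k:=e^{X_k}G_{k-1}$ for $k>j$. As $q$ is Schwartz, $G_k$ converges in $C^1$ to a matrix $G$. This matrix preserves $\form\cdot$ and tends to $I$ as $|x|\to\infty$. Using $X_k'=\ul{q_k}$ and $e^{-X}(e^X)'=\int_0^1e^{-\tau X}X'e^{\tau X}\,d\tau$, induction on $k$ gives
\[
G_k^{-1}\bigl(\ul{q_{\leq k}}\,G_k-G_k'\bigr)=\ul{q_{\leq j}}+\sum_{j<l\leq k}G_{l-1}^{-1}R_lG_{l-1},
\]
where
\[
R_k:=\bigl[e^{-X_k}\ul{q_{\leq k}}\,e^{X_k}-\ul{q_{\leq k}}\bigr]-\int_0^1\bigl[e^{-\tau X_k}\ul{q_k}\,e^{\tau X_k}-\ul{q_k}\bigr]\,d\tau.
\]
Write $X:=\sum_{k>j}X_k$. Then $\phi:=G^{-1}\mu$ satisfies $\phi(-\infty)=e_1$ and
\begin{equation}\label{phi eqn}
\phi'=(\kappa\sigma-\kappa+W+V)\phi,
\end{equation}
where
\[
W:=\ul{q_{\leq j}}+2\kappa\sigma X,\qquad
V:=\kappa\bigl(G^{-1}\sigma G-\sigma-2\sigma X\bigr)+\sum_{k>j}G_{k-1}^{-1}R_kG_{k-1}.
\]
The matrix $W$ is off-diagonal and $\|W\|_2\lesssim\kappa^{1/2}\beta^{1/2}$.

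Expand $G$ and $G^{-1}$ as power series in the $X_k$. In each series, the terms of degree $l$ have total norm at most $h^l/l!$. They are diagonal for even $l$ and off-diagonal for odd $l$. Hence the first term in $V$ is $O(\kappa h^2e^{2h})$, and its off-diagonal part is $O(\kappa h^3e^{2h})$.

Similarly, $|R_k|\lesssim f_k$, and the off-diagonal part of $R_k$ is $O(|X_k|f_k)$. If $q$ is real, then all the matrices appearing in $R_k$ commute, so $R_k=0$. Together with \eqref{beta} and \eqref{g bound}, these observations give
\begin{equation}\label{V bound}
\|V\|_1\lesssim\beta,\qtq{and}\|V_{21}\|_1\lesssim\beta^{3/2}+\int h\sum_{k>j}f_k\,dx\quad\text{if }\|h\|_\infty\leq1.
\end{equation}

\step{Step 3: The transformed equation.}
In integral form, \eqref{phi eqn} reads
\begin{equation}\label{phi int}
\phi_1=1+\int_{-\infty}^x[(W+V)\phi]_1,\qquad\phi_2=(2\kappa+\p)^{-1}[(W+V)\phi]_2.
\end{equation}
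The operator $(2\kappa+\p)^{-1}$ is convolution with $e^{-2\kappa x}\one_{x>0}$. With respect to the norm $\|\phi_1\|_\infty+\|\phi_2\|_\infty+\kappa^{1/2}\|\phi_2\|_2$, the linear operator in \eqref{phi int} therefore has norm
\[
\lesssim\kappa^{-\frac12}\|W\|_2+\|V\|_1\lesssim\beta^{1/2}.
\]
For $\delta_0$ small, we deduce that $\phi-e_1=O(\beta^{1/2})$ in this norm. This proves \eqref{pointwise}.

The ratio $u:=\phi_2/\phi_1$ obeys $\|u\|_\infty+\kappa^{1/2}\|u\|_2\lesssim\beta^{1/2}$ and
\[
(2\kappa+\p)u=W_{21}+\mathcal E,\qquad\mathcal E:=V_{21}+(V_{22}-V_{11})u-(W+V)_{12}u^2.
\]
Thus $\|\mathcal E\|_1\lesssim\|V_{21}\|_1+\beta^{3/2}$. Since $W_{21}+(2\kappa+\p)X_{21}=r$, we obtain
\begin{equation}\label{u+X}
u+X_{21}=Y+(2\kappa+\p)^{-1}\mathcal E.
\end{equation}

\step{Step 4: Undoing the gauge.}
The function $g:=h+|u|$ satisfies \eqref{g hyp}. By the expansion of $G$,
\[
\frac{\mu_1}{\phi_1}=1+O(g^2e^h),\qquad\frac{\mu_2}{\phi_1}=u+X_{21}+O(g^3e^h),\qquad\frac{\form\mu}{|\phi_1|^2}=1\mp|u|^2.
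\]
Consequently,
\[
\bigl|\omega-(u+X_{21})\bigr|+\Bigl|\sqrt{\rho/2\kappa}-|u+X_{21}|\Bigr|\lesssim g^3e^{4h}.
\]
Combining this with \eqref{u+X}, and with \eqref{g bound} for $p=3$ and $p=6$, we bound the left-hand side of \eqref{main est} by a multiple of $\|V_{21}\|_1+\beta^{3/2}$. Both \eqref{main est} and \eqref{refined} now follow from \eqref{V bound}.
\end{proof}

The next lemma is where the exponent $\gamma=\frac12$ enters.

\begin{lem}[Summing the errors]\label{L:beta}
There exists $\delta_1>0$ so that the following holds in either setting. If $q\in\Schwartz$ and $\|q\|_*\leq\delta_1$, then Proposition~\ref{P:Jost} applies for all $j\geq0$, and
\begin{equation}\label{beta sum}
\|w_j\beta_j\|_{\ell^p}\lesssim\|q\|_*\|w_jc_j\|_{\ell^p}
\end{equation}
uniformly over all non-decreasing weights $w\geq0$. Here $p=2$ in the complex setting and $1\leq p\leq\infty$ in the real setting. Moreover,
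\begin{equation}\label{beta decay}
\beta_j\lesssim\frac{\|q\|_*^2}{j+1}\quad\text{(complex setting)},\qquad\beta_j\lesssim\sup_{k\geq j}c_k^2\quad\text{(real setting)}.
\end{equation}
\end{lem}

\begin{proof}
In the real setting, $w_j\beta_j\lesssim\|q\|_*\sum_{k\geq j}2^{(j-k)/12}w_kc_k$, and \eqref{beta sum} follows from Young's inequality. The bound \eqref{beta decay} is clear.

In the complex setting, Cauchy--Schwarz gives $\sum_{j<l<k}c_l\leq\delta_1(\log\frac{k+1}{j+1})^{1/2}$. For $\delta_1$ small, therefore,
\begin{equation}\label{exp sum}
\exp\Bigl(C_0\sum_{j<l<k}c_l\Bigr)\lesssim\Bigl(\frac{k+1}{j+1}\Bigr)^{\frac14}\qtq{and}\beta_j\lesssim\sum_{k\geq j}c_k^2\Bigl(\frac{k+1}{j+1}\Bigr)^{\frac14}.
\end{equation}
This yields \eqref{beta decay}. By Minkowski's inequality and the monotonicity of $w$,
\[
\|w_j\beta_j\|_{\ell^2}\lesssim\sum_{k\geq0}w_kc_k^2\Bigl[\sum_{j=0}^k\Bigl(\frac{k+1}{j+1}\Bigr)^{\frac12}\Bigr]^{\frac12}\lesssim\sum_{k\geq0}w_kc_k^2\sqrt{k+1},
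\]
and \eqref{beta sum} follows from Cauchy--Schwarz.
\end{proof}

The function $h_j$ is not bounded in terms of $\|q\|_*$, so we will use \eqref{pointwise} only at selected points. We say that $x$ is \emph{$A$-good} for $q$ if
\[
\sum_{k\geq1}2^{k/4}|X_k(x)|\leq A.
\]
At such points, $h_j(x)\leq A2^{-j/4}$ for all $j\geq0$. By \eqref{Bernstein} and Chebyshev's inequality,
\begin{equation}\label{bad set}
\bigl|\{x\in\R:x\text{ is not $A$-good for }q\}\bigr|\lesssim A^{-2}\|q\|_*^2.
\end{equation}

\begin{lem}[Continuity]\label{L:cts}
In either setting, let $q_n,\tilde q_n\in\Schwartz$ have base norm at most $\delta_1$ and satisfy $\|q_n-\tilde q_n\|_*\to0$. Fix $A$ and suppose $x_n$ is $A$-good for both $q_n$ and $\tilde q_n$. Then for $1\leq\kappa\leq2$,
\[
|\mu(\kappa;x_n;q_n)-\mu(\kappa;x_n;\tilde q_n)|+|\nu(\kappa;x_n;q_n)-\nu(\kappa;x_n;\tilde q_n)|\to0.
\]
\end{lem}

\begin{proof}
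We use the proof of Proposition~\ref{P:Jost} with $j=0$, marking the objects built from $\tilde q_n$ with tildes. Let $\Delta_n:=\sum_{k\geq1}|X_k-\tilde X_k|$. Then $\|\Delta_n\|_2\to0$, and for every $K\geq1$,
\[
\Delta_n(x_n)\lesssim K\|q_n-\tilde q_n\|_*+A2^{-K/4}.
\]
Hence $W-\tilde W\to0$ in $L^2$ and $|G-\tilde G|(x_n)\leq e^{2A}\Delta_n(x_n)\to0$.

The first terms of $V$ and $\tilde V$ differ by $O\bigl(\Delta_n(h+\tilde h)e^{2(h+\tilde h)}\bigr)$, which tends to zero in $L^1$ by \eqref{exp}. The series in $V$ is present only in the complex setting. Each of its terms is a Lipschitz function of $q$ with values in $L^1$. By \eqref{exp sum}, its tail over $k>K$ has $L^1$ norm $O(K^{-3/4})$. Thus $V-\tilde V\to0$ in $L^1$.

The contractions \eqref{phi int} now show that $\phi-\tilde\phi\to0$ uniformly. As $\mu=G\phi$, this proves the claim for $\mu$. The claim for $\nu$ follows by reflection.
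\end{proof}

\section{Conservation laws and dynamics}\label{S:4}

Let $q(t)$ be a Schwartz solution of \eqref{H}. By the compatibility of \eqref{Lax}, the operator $\p_t-B$ maps solutions of the spatial equation to solutions. Applying it to $e^{\kappa x}\mu$ and $e^{-\kappa x}\nu$ and comparing behavior at spatial infinity gives
\begin{equation}\label{Jost dynamics}
\p_t\mu=(B-\theta)\mu\qtq{and}\p_t\nu=(B+\theta)\nu.
\end{equation}
As $B$ is traceless, $a(\kappa)$ and $\alpha(\kappa)$ are conserved.

\begin{prop}[A priori bounds and equicontinuity]\label{P:apriori}
There exists $\delta>0$ so that, in either setting, every Schwartz solution with $\|q(0)\|_*\leq\delta$ satisfies $\|q(t)\|_*\leq\delta_1$ and
\begin{equation}\label{apriori}
\|\one_{k\geq K}w_kc_k(q(t))\|_{\ell^p}\lesssim\|\one_{k\geq K}w_kc_k(q(0))\|_{\ell^p},
\end{equation}
uniformly for $t\in\R$ and $K\geq0$. Moreover, $\alpha(\kappa)\lesssim1$ for all $\kappa\geq1$.
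\end{prop}

\begin{proof}
Suppose $\|q\|_*\leq\delta_1$. By \eqref{main est}, we have $\alpha(\kappa)\lesssim1$ for $\kappa\geq1$ and
\begin{equation}\label{alpha vs c}
\bigl|\sqrt{\alpha(2^j)}-c_j\bigr|\lesssim\beta_j.
\end{equation}
After decreasing $\delta_1$, the estimate \eqref{beta sum} gives
\[
\bigl\|w_j\sqrt{\alpha(2^j)}\bigr\|_{\ell^p}\approx\|w_jc_j\|_{\ell^p}
\]
for every non-decreasing weight for which the right-hand side is finite. The left-hand side is conserved. Applying this first to the base norm, a continuity argument shows that $\|q(t)\|_*\lesssim\delta$ for all $t$. We may then apply it to the weight $\one_{k\geq K}w_k$.
\end{proof}

For fixed $x$, define the propagator $T(\kappa;t)$ by $\p_tT=B(\kappa)T$ and $T(\kappa;0)=I$. It is entire in $\kappa$ and has determinant one. By \eqref{B symmetry} and \eqref{Jost dynamics},
\begin{gather}
T(-\bar\kappa;t)^*J\,T(\kappa;t)=J\quad\text{for all }\kappa\in\C,\label{T symmetry}\\
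T(\kappa;t)=\Psi(\kappa;t)\,e^{t\theta(\kappa)\sigma}\,\Psi(\kappa;0)^{-1}\quad\text{if }\Re\kappa>0\text{ and }a(\kappa)\neq0.\label{T factor}
\end{gather}
In particular, $|T(-\bar\kappa;t)|=|T(\kappa;t)|$.

We call two sequences $q_n,\tilde q_n$ of Schwartz solutions a \emph{matched pair} if their initial data have base norm at most $\delta$ and converge in $Z$ to the same limit. For such a pair, \eqref{beta decay} and \eqref{apriori} give
\begin{equation}\label{uniform beta}
\beta_j^*:=\sup_n\,\sup_{t\in\R}\,\bigl[\beta_j(q_n(t))+\beta_j(\tilde q_n(t))\bigr]\to0\qtq{as}j\to\infty.
\end{equation}

The following proposition is the heart of the paper.

\begin{prop}[Rigidity]\label{P:rigid}
Let $q_n,\tilde q_n$ be a matched pair, let $t_n$ be a bounded sequence, and fix $A$. Suppose $x_n$ is $A$-good for each of $q_n(0)$, $\tilde q_n(0)$, $q_n(t_n)$, and $\tilde q_n(t_n)$. Then for every real $\kappa\geq1$,
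\[
\mu(\kappa;x_n;q_n(t_n))-\mu(\kappa;x_n;\tilde q_n(t_n))\to0\qtq{and}\alpha(\kappa;q_n)-\alpha(\kappa;\tilde q_n)\to0.
\]
\end{prop}

\begin{proof}
It suffices to prove the claim along a subsequence of any given subsequence. All Jost solutions and propagators are evaluated at $x_n$, and implicit constants may depend on $A$ and $\sup|t_n|$.

\step{Step 1: Limits of the Jost solutions.}
By \eqref{pointwise}, all four potentials satisfy
\begin{equation}\label{normalization}
|\mu(\kappa)-e_1|+|\nu(\kappa)-e_2|\lesssim2^{-j/4}+(\beta_j^*)^{1/2}\qtq{for}2^j\leq\kappa\leq2^{j+1},\quad j\geq0.
\end{equation}
They also satisfy $|a(\kappa)|=e^{\pm\alpha(\kappa)}\approx1$ for $\kappa\geq1$. Lemma~\ref{L:log} then gives
\begin{equation}\label{area}
\iint_{|\kappa|<N,\ \Re\kappa>0}\log|\Psi|\lesssim N^2\quad\text{uniformly in $n$ and $N\geq1$}.
\end{equation}

The functions $\mu$ and $\nu$ are locally bounded on $\Re\kappa>0$, uniformly in $n$. In the focusing case they are bounded by one. In the defocusing case, this follows from \eqref{normalization} and Harnack's inequality for the non-negative harmonic functions $\log|\mu_1|$ and $\log|\nu_2|$. After passing to a subsequence, all of them converge locally uniformly, and the limiting Wronskians do not vanish on $[1,\infty)$. Hence, outside a discrete subset $\mathcal D$ of the half-plane that avoids $[1,\infty)$,
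\[
\Psi_n(0)\to\Psi^0,\quad\tilde\Psi_n(0)\to\tilde\Psi^0,\quad\Psi_n(t_n)\to\Psi^1,\quad\tilde\Psi_n(t_n)\to\tilde\Psi^1.
\]

By Lemma~\ref{L:cts}, the two sets of limiting Jost solutions at time zero agree for $\kappa\in[1,2]$. By analyticity, they agree on the whole half-plane. Thus $\Psi^0=\tilde\Psi^0$ and the limiting Wronskians coincide. The latter proves the claim about $\alpha$.

\step{Step 2: An entire limit.}
Let $T_n$ and $\tilde T_n$ be the propagators of the two solutions up to time $t_n$. By \eqref{T symmetry}, \eqref{T factor}, and \eqref{area},
\[
\iint_{|\kappa|<N}\bigl(\log|T_n|+\log|\tilde T_n|\bigr)\lesssim N^{m+2}.
\]
Both logarithms are non-negative and subharmonic on $\C$, so $T_n$ and $\tilde T_n$ are locally bounded, uniformly in $n$. Along a further subsequence, $T_n\tilde T_n^{-1}$ converges locally uniformly to an entire function $E$ with $\det E=1$. This function inherits \eqref{T symmetry}, and so $|E(-\bar\kappa)|=|E(\kappa)|$. By \eqref{T factor},
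\[
T_n\tilde T_n^{-1}=\Psi_n(t_n)\,e^{t_n\theta\sigma}\bigl[\Psi_n(0)^{-1}\tilde\Psi_n(0)\bigr]e^{-t_n\theta\sigma}\,\tilde\Psi_n(t_n)^{-1}.
\]
For fixed $\kappa\notin\mathcal D$ in the half-plane, the bracket tends to $I$ and the exponentials are bounded. Therefore
\begin{equation}\label{E}
E=\Psi^1(\tilde\Psi^1)^{-1}\qtq{on}\{\Re\kappa>0\}\setminus\mathcal D.
\end{equation}

\step{Step 3: Liouville's theorem.}
From \eqref{area}, \eqref{E}, Fatou's lemma, and the symmetry of $|E|$, we get
\[
\iint_{|\kappa|<N}\log|E|\lesssim N^2\qtq{for all}N\geq1.
\]
As $\log|E|$ is non-negative and subharmonic, it follows that $\log|E|\lesssim1$ on $|\kappa|\leq N/2$, uniformly in $N$. So $E$ is constant. By \eqref{uniform beta} and \eqref{normalization}, both $\Psi^1$ and $\tilde\Psi^1$ tend to $I$ as $\kappa\to+\infty$. Hence $E\equiv I$ and $\Psi^1=\tilde\Psi^1$. Comparing first columns completes the proof.
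\end{proof}

\section{Well-posedness}\label{S:5}

We now convert Proposition~\ref{P:rigid} into convergence in norm.

\begin{prop}\label{P:converge}
For any matched pair $q_n,\tilde q_n$ and any $\tau>0$,
\[
\sup_{|t|\leq\tau}\|q_n(t)-\tilde q_n(t)\|_Z\to0\qtq{as}n\to\infty.
\]
\end{prop}

\begin{proof}
Choose any $t_n\in[-\tau,\tau]$ and fix $\kappa=2^j\geq1$. Let $\rho_n$, $\omega_n$, and $F_n$ be the functions from Section~\ref{S:3} associated to $q_n(t_n)$. Those associated to $\tilde q_n(t_n)$ carry tildes.

\step{Step 1: Convergence in measure.}
Let $\mathcal G_n(A)$ be the set of points that are $A$-good for all four potentials in Proposition~\ref{P:rigid}. On this set the Jost solutions are bounded, by \eqref{pointwise}. Moreover, $\form\mu\approx1$ everywhere, by \eqref{alpha}. Since Proposition~\ref{P:rigid} applies to every sequence $x_n\in\mathcal G_n(A)$, we have
\begin{equation}\label{in measure}
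\sup_{x\in\mathcal G_n(A)}\bigl(|\omega_n-\tilde\omega_n|+|F_n-\tilde F_n|\bigr)\to0\qtq{and}F_n(+\infty)-\tilde F_n(+\infty)\to0.
\end{equation}
By \eqref{bad set}, the complement of $\mathcal G_n(A)$ has measure $O(A^{-2})$. Thus $\omega_n-\tilde\omega_n\to0$ in measure.

\step{Step 2: Tightness.}
We claim that
\begin{equation}\label{tight}
\lim_{R\to\infty}\,\limsup_{n\to\infty}\int_{|x|>R}\rho_n\,dx=0.
\end{equation}
If not, then along a subsequence $\int_{|x|>R_n}\rho_n\geq\eps>0$ with $R_n\to\infty$. For a single Schwartz solution, $\int_{|x|>R}\rho$ is continuous in $t$ by \eqref{alpha}. By Dini's theorem, it tends to zero as $R\to\infty$ uniformly for $|t|\leq\tau$. We may therefore choose $k(n)\to\infty$ so slowly that
\[
\int_{|x|>R_n-1}\rho\bigl(x;q_{k(n)}(t_n)\bigr)\,dx\to0.
\]
The sequences $q_n$ and $q_{k(n)}$ form a matched pair. For $A$ large and fixed, the corresponding good set meets both $[-R_n,1-R_n]$ and $[R_n-1,R_n]$. Applying \eqref{in measure} to this pair at two such points shows that $\int_{|x|>R_n}\rho_n\to0$, a contradiction. This proves \eqref{tight}. The same holds for $\tilde\rho_n$.

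\step{Step 3: Convergence of $\omega$.}
By \eqref{main est}, the functions $\omega_n-\tilde\omega_n$ are bounded in $L^2$. Step~1 then implies that they tend to zero in $L^1([-R,R])$ for each $R$. To treat $|x|>R$, we note that
\[
|\omega|^2=\tfrac\rho{2\kappa}\bigl(1\pm\tfrac\rho{2\kappa}\bigr),\qtq{so that}|\omega|\leq\sqrt\rho+\rho.
\]
Together with \eqref{tight}, this shows that $\omega_n-\tilde\omega_n\to0$ in $L^1+L^2$. Hence
\begin{equation}\label{omega converges}
\|P_{\leq K}(\omega_n-\tilde\omega_n)\|_2\to0\qtq{for every}K\geq0.
\end{equation}

\step{Step 4: Recovering the potential.}
Since $r=2\kappa Y+Y'$, Bernstein's inequality and \eqref{main est} give
\[
\|P_{\leq K}(r-2\kappa\omega)\|_2\lesssim2^{K/2}\kappa\|Y-\omega\|_1+2^K\kappa^{-1}\|r_{\leq K}\|_2\lesssim_K\beta_j^*+2^{-j}
\]
for each of $q_n(t_n)$ and $\tilde q_n(t_n)$. Combining this with \eqref{omega converges}, we find
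\[
\limsup_{n\to\infty}\bigl\|P_{\leq K}\bigl[q_n(t_n)-\tilde q_n(t_n)\bigr]\bigr\|_2\lesssim_K\beta_j^*+2^{-j}.
\]
As $j$ was arbitrary, \eqref{uniform beta} shows that the left-hand side vanishes. By \eqref{tail} and \eqref{apriori}, the remaining high frequencies tend to zero in $Z$ as $K\to\infty$, uniformly in $n$. Thus $\|q_n(t_n)-\tilde q_n(t_n)\|_Z\to0$.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{T:complex}(i) and~\ref{T:real}(i)]
First let $Z$ be any of the spaces from Section~\ref{S:2}. By scaling, it suffices to work on the open set $\{q\in Z:\|q\|_*<\delta\}$. Given $q$ in this set, choose Schwartz data converging to it in $Z$. Any two subsequences of the corresponding solutions form a matched pair. By Proposition~\ref{P:converge}, these solutions are Cauchy in $C([-\tau,\tau];Z)$ for every $\tau$, and their limit $\Phi(\cdot,q)$ does not depend on the approximation.

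If $q^{(n)}\to q$ in $Z$, choose Schwartz data within $\frac1n$ of $q^{(n)}$ whose solutions are within $\frac1n$ of $\Phi(\cdot,q^{(n)})$ on $[-\tau,\tau]$. This shows that $\Phi(\cdot,q^{(n)})\to\Phi(\cdot,q)$ in $C([-\tau,\tau];Z)$. Thus $\Phi$ is jointly continuous. By density, it obeys the group law.

It remains to treat $H^s$ with $s\geq0$. We use the following result of Koch and Tataru \cite[Theorem~1.1 and Section~2]{KT}. On a ball around the origin in $H^s$, there is a real-analytic functional $E_s$, depending on $q$ only through the transmission coefficient $1/a$, such that
\[
\bigl|E_s(q)-\|q\|_{H^s}^2\bigr|\lesssim\|q\|_{H^s}^4.
\]
In particular, $E_s$ is conserved by Schwartz solutions of \eqref{H}. On a smaller closed ball $\mathcal B$, we have $E_s(q)\approx\|q\|_{H^s}^2$ and, by continuity of the Hessian,
\begin{equation}\label{convex}
E_s(f)\geq E_s(g)+DE_s(g)[f-g]+\tfrac12\|f-g\|_{H^s}^2\qtq{for}f,g\in\mathcal B.
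\end{equation}
For small $\eps$, Schwartz solutions that start in $\mathcal U:=\{q\in\mathcal B:E_s(q)<\eps\}$ remain there. By scaling, it suffices to consider data in $\mathcal U$.

Let Schwartz data $q_n\to q\in\mathcal U$ in $H^s$ and let $t_n\to t$. We already know that $\Phi(t_n,q_n)\to g:=\Phi(t,q)$ in $H^{-1/4}$, and hence weakly in $H^s$. By \eqref{convex},
\begin{equation}\label{RR}
E_s(q)=\lim_{n\to\infty}E_s(\Phi(t_n,q_n))\geq E_s(g)+\tfrac12\limsup_{n\to\infty}\|\Phi(t_n,q_n)-g\|_{H^s}^2.
\end{equation}
In particular, $E_s(g)\leq E_s(q)$ and $g\in\mathcal U$. Since $\Phi(-t,g)=q$, the same argument gives $E_s(q)\leq E_s(g)$. So \eqref{RR} forces $\Phi(t_n,q_n)\to g$ in $H^s$. Joint continuity on $\R\times\mathcal U$ follows by approximating with Schwartz data, as before.
\end{proof}

\appendix
\section{Ill-posedness}\label{S:A}

Theorem~\ref{T:complex}(ii) will follow by rescaling the solutions constructed in the next proposition.

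\begin{prop}[Creation of a non-zero mean]\label{P:mean}
Fix $m\geq2$ and either sign. For every sufficiently large integer $D$, there are a Schwartz solution $q$ of \eqref{H} and a time $t_*\in(0,1]$ such that
\begin{gather}
c_k(q(0))\lesssim D^{-1}2^{-\frac12\dist(k,[1,D])}+D^{-\frac12}2^{-\frac12|k-4D|}\qtq{for all}k\in\Z,\label{A:small}\\
|\hat q(t_*,\xi)|\gtrsim D^{-1}\qtq{for all}|\xi|\leq2^{-8D}.\label{A:large}
\end{gather}
\end{prop}

\begin{proof}
Let $\eta>0$ be a small constant, depending only on $m$. Within this proof, implicit constants are independent of $\eta$ and $D$, and $D$ is always large in terms of $\eta$. Set
\[
\lambda:=2^D,\qquad\Lambda:=\lambda^4,\qquad\eps:=\eta^2D^{-\frac12},\qquad j_0:=-8D,\qquad\kappa_0:=2^{j_0}.
\]
Note that $D\eps^2=\eta^4$.

Fix $\chi\in C_c^\infty((-1,1))$ with $0\leq\chi\leq1$ and $\chi=1$ on $[-\frac12,\frac12]$. Let $\varphi$ be the positive multiple of $e^{ix}\chi(\eta x)$ with $\|\varphi\|_2=1$. We take $q(0):=v+b$, where
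\[
v(x):=\frac{\eta^3}{D}\sum_{l=1}^D\p_x\bigl[\chi(2^lx)\bigr]\qtq{and}b(x):=\eps\,\p_x\bigl[\varphi(\Lambda x)\bigr].
\]
We refer to $v$ as the peak and to $b$ as the packet. Both are supported in $[-1,1]$, and $\p^{-1}v=\eta^3$ on an interval containing the support of $b$. We have $\|q(0)\|_1\lesssim1$ and $\|q(0)\|_2\lesssim\eps\Lambda^{1/2}$. The inequality $c_k(f)^2\leq\min\{2^{-k-1}\|f\|_2^2,\,2^{k+1}\|\p^{-1}f\|_2^2\}$ gives
\[
c_k(q(0))\lesssim\bar c_k:=\eta^3D^{-1}2^{-\frac12\dist(k,[1,D])}+\eps2^{-\frac12|k-4D|},
\]
which implies \eqref{A:small}.

\step{Step 1: Frequency localization.}
We claim that for all $t\in\R$ and $k\geq j_0$,
\begin{equation}\label{A:envelope}
c_k(q(t))\lesssim\bar c_k+\eps^2\one_{k\leq4D},\qquad\beta_k(q(t))\lesssim\eps^2,\qquad h_k\leq1.
\end{equation}
Suppose that at some time $\sum_{k\geq j_0}c_k\leq\eta$ and $\sum_{k\geq j_0}c_k^2\leq C_1\eps^2$. This holds initially if $C_1$ is a large constant. Then $\beta_k\lesssim C_1\eps^2$ and Proposition~\ref{P:Jost} applies for all $k\geq j_0$. By \eqref{alpha vs c} and the conservation of $\alpha$, we get $c_k\lesssim\bar c_k+C_1\eps^2$. For $k>4D$, conservation of mass gives $c_k\lesssim\bar c_k$. Summing, we find
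\[
\sum_{k\geq j_0}c_k\lesssim\eta^3+C_1\eta^4\qtq{and}\sum_{k\geq j_0}c_k^2\lesssim(1+C_1^2\eta^4)\eps^2.
\]
For $C_1$ large and then $\eta$ small, this improves both hypotheses. A continuity argument yields \eqref{A:envelope}. In particular, $|\mu|\lesssim1$ and $\form\mu\approx1$ for all real $\kappa\geq\kappa_0$.

\step{Step 2: A lower bound on the conserved quantity.}
Consider the system $\psi'=\ul{q(0)}\,\psi$. We have $\int b=0$, $\int b\,\overline{\p^{-1}b}=i\eps^2$, and $\|b\|_1\lesssim\eta^{-1/2}\eps$. By the Dyson series, the transfer matrix across the support of $b$ is
\[
I\pm i\eps^2\sigma+O(\eta^{-3/2}\eps^3).
\]
As $v$ is real, the transfer matrices to the left and to the right of this support are $e^H$ and $e^{-H}$, where $H:=\eta^3\ul1$. Since $e^{-H}\sigma e^H=\sigma e^{2H}$, the transfer matrix across $[-1,1]$ is
\[
I\pm i\eps^2\sigma e^{2H}+O(\eta^{-3/2}\eps^3).
\]
Its lower-left entry has modulus comparable to $\eta^3\eps^2$.

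Changing the spectral parameter from $0$ to $\kappa_0$ produces an error $O(\kappa_0)$. Hence $|\mu_2(\kappa_0;1)|\gtrsim\eta^3\eps^2$ at time zero. For $x\geq1$, we have $\mu_2(x)=\mu_2(1)e^{-2\kappa_0(x-1)}$. Integrating $\rho$ over this region gives
\begin{equation}\label{A:alpha}
\sqrt{\alpha(\kappa_0)}\gtrsim\eta^3\eps^2.
\end{equation}

\step{Step 3: The packet leaves.}
Put $t_*:=\lambda/(m\Lambda^{m-1})$ and $x_*:=(-1)^m\lambda$. We will show that
\begin{equation}\label{A:packet}
\|(x-x_*)q(t_*)\|_2\lesssim\eta\eps\lambda\Lambda^{\frac12}.
\end{equation}
The rescaled solution $u(t,x):=\Lambda^{-1}q(\Lambda^{-m}t,\Lambda^{-1}x)$ satisfies $u(0)=\eps\varphi'+O(\lambda^{-3/2})$ in $H^m$. For $l\leq2m$, the monomials in (F2) contain at most $2m-2$ derivatives. Integrating by parts, we get $|\int p_l|\lesssim\|u\|_{H^m}^4$ whenever $\|u\|_{H^m}\leq1$. By (F2) and continuity in time,
\begin{equation}\label{A:Hm}
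\|u(t)\|_{H^m}\lesssim\eps\qtq{for all}t\in\R.
\end{equation}

Let $\Omega(\xi):=(-\xi)^m$ be the dispersion relation. The function $\hat\varphi$ is concentrated where $|\xi-1|\lesssim\eta$. Applying (F2) to the polynomial $[\Omega'(\xi)-\Omega'(1)]^2$, we obtain
\[
\bigl\|[\Omega'(-i\p)-\Omega'(1)]u(t)\bigr\|_2^2\lesssim\eta^2\eps^2+\eps^4\lesssim\eta^2\eps^2.
\]
Now set $y:=x-\Omega'(1)t$. By (F3),
\[
\frac d{dt}\|yu\|_2^2=2\Re\int\overline{yu}\,[\Omega'(-i\p)-\Omega'(1)]u\,dx+\int y\,\mathcal J\,dx,
\]
where $\mathcal J$ is a sum of monomials in $u$ of weight $m+1$ and degree at least four. In each monomial, we integrate by parts until one factor carries no derivatives. By \eqref{A:Hm}, the last integral is then $O(\eps^3\|yu\|_2+\eps^4)$. Therefore
\[
\|yu(t)\|_2\lesssim\|xu(0)\|_2+1+\eta\eps t\lesssim\Lambda^{\frac12}+\eta\eps t\qtq{for}t\geq0.
\]
Taking $t=\Lambda^mt_*=\lambda\Lambda/m$ and undoing the scaling proves \eqref{A:packet}.

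\step{Step 4: The peak stays.}
Let $1\leq\kappa\leq\lambda$. By \eqref{alpha} and \eqref{Jost dynamics},
\[
\p_tF=\pm\form\mu^{-1}\Re\bigl\{\mu^*J[B(\kappa)-\theta(\kappa)]\mu\bigr\}.
\]
By \eqref{B symmetry}, the term $B(0)$ makes no contribution. Hence
\[
|\p_tF|\lesssim\lambda^m+\sum_{l=1}^{m-1}\lambda^{m-l}|S_l|.
\]
Rescaling \eqref{A:Hm} gives $\|S_l\|_2\lesssim\Lambda^{l-\frac12}$. Moreover, $t_*\lambda^m\leq\lambda^{-1}$ and $t_*\lambda\Lambda^{m-\frac32}\leq1$. Thus $F(t_*)-F(0)$ is the sum of a term that is $O(\lambda^{-1})$ in $L^\infty$ and a term that is $O(1)$ in $L^2$. Each of the two intervals $\frac\lambda8\leq|x|\leq\frac\lambda4$ therefore contains a point at which $|F(t_*)-F(0)|\lesssim\lambda^{-1/2}$.

At time zero, $\int_{|x|>\lambda/8}\rho$ is exponentially small in $\lambda$. As $\alpha$ is conserved, we deduce that $\int_{|x|>\lambda/4}\rho\lesssim\lambda^{-1/2}$ at time $t_*$. By \eqref{main est} and \eqref{A:envelope},
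\[
\kappa^{\frac12}\|Y(t_*)\|_{L^2(|x|>\lambda/4)}\lesssim\eps^2.
\]
When $\kappa=2^k$, the function $\p^{-1}r_k$ is the convolution of $Y$ with $2^k\mathcal K(2^k\cdot)$ for a fixed $\mathcal K\in\Schwartz$. Consequently,
\begin{equation}\label{A:peak}
|X_k(t_*,x)|\lesssim\eps^2\qtq{for}1\leq k\leq D\text{ and }|x|\geq\tfrac\lambda2.
\end{equation}

\step{Step 5: Conclusion.}
From now on, everything is evaluated at time $t_*$. By \eqref{A:envelope} and \eqref{A:peak},
\[
h_{j_0}\lesssim\eta^3\ \text{ on }\R,\qquad h_{j_0}\lesssim\eta^4\ \text{ on }\{|x|\geq\tfrac\lambda2\},\qquad\sum_{k>j_0}\|f_k\|_1\lesssim\eps^2.
\]
It remains to estimate $f_k$ on $I:=\{|x|<\frac\lambda2\}$. Let $L:=\log_2(1/\eta)$. By \eqref{A:envelope}, the indices $k>j_0$ with $|k-4D|>L$ satisfy
\[
\sum\|f_k\|_1\lesssim\sum c_k^2\lesssim\eta^6D^{-1}+2^{-L}\eps^2+D\eps^4\lesssim\eta\eps^2.
\]
If $|k-4D|\leq L$, then $c_k\lesssim\eps2^{-|k-4D|/2}$. The rapid decay of the Littlewood--Paley kernels and \eqref{A:packet} then give
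\[
\int_If_k\,dx\lesssim2^{-k/2}c_k\Bigl[\|q\|_{L^2(|x|<3\lambda/4)}+\lambda^{-1}\|q\|_2\Bigr]\lesssim\eta\eps^2.
\]
Inserting these bounds into \eqref{refined}, we obtain
\[
\bigl|\sqrt{\alpha(\kappa_0)}-c_{j_0}\bigr|\lesssim\eps^3+L\eta^4\eps^2.
\]
We now fix $\eta$ small enough that \eqref{A:alpha} implies $c_{j_0}\gtrsim\eta^3\eps^2=\eta^7D^{-1}$.

Finally, \eqref{A:packet} gives $\|xq\|_2\lesssim\lambda^3$, so that $|\hat q(\xi)-\hat q(0)|\lesssim\lambda^3|\xi|^{1/2}$. We use this for $|\xi|\leq1$ and the conservation of mass for $|\xi|>1$. This yields
\[
c_{j_0}^2\lesssim|\hat q(0)|^2+\lambda^6\kappa_0\log(1/\kappa_0)+\kappa_0\Lambda\lesssim|\hat q(0)|^2+\lambda^{-1}.
\]
Hence $|\hat q(\xi)|\gtrsim\eta^7D^{-1}$ for $|\xi|\leq\kappa_0$, which is \eqref{A:large}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:complex}(ii)]
Let $q$ be as in Proposition~\ref{P:mean} and let $K\geq16D$ be an integer. Consider the solution $q^K(t,x):=2^Kq(2^{mK}t,2^Kx)$. By \eqref{A:small} and \eqref{A:large},
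\[
\|q^K(0)\|_{H^{-\frac12,\gamma}}^2\lesssim\frac{K^{2\gamma}}D\qtq{and}\|q^K(2^{-mK}t_*)\|_{H^{-\frac12,\gamma}}^2\gtrsim\frac{K^{1+2\gamma}}{D^2}.
\]
As $\gamma<\frac12$, we may choose $\vartheta$ with $2\gamma<\vartheta<\frac12+\gamma$. Taking $D=\lfloor K^\vartheta\rfloor$ and sending $K\to\infty$ completes the proof.
\end{proof}

\begin{rem}
The same arguments settle more general weights. Let $w$ be positive and non-decreasing with $w_{2k}\lesssim w_k$, and let $Z$ have norm $\|w_kc_k\|_{\ell^2}$. If $w_k^2\gtrsim k$, then Sections~\ref{S:2}--\ref{S:5} apply verbatim and \eqref{H} is globally well-posed in $Z$. Otherwise, $w_K^2/K\to0$ along a sequence. The two bounds above become $w_K^2/D$ and $Kw_K^2/D^2$, and the choice $D\approx w_K^{3/2}K^{1/4}$ gives instantaneous norm inflation.
\end{rem}

We turn to Theorem~\ref{T:real}(ii). Well-posedness for $s\geq-\frac12$ was proved in Section~\ref{S:5}. In the focusing case, instantaneous norm inflation for real solutions and $s<-\frac12$ is \cite[Proposition~A.3]{HKV}. The defocusing case is supplied by our last result.

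\begin{prop}\label{P:real ill}
There are real Schwartz solutions $q_n$ of the defocusing \eqref{mKdV} with the following property. For every $s<-\frac12$ and $\tau>0$, we have $q_n(0)\to0$ in $H^s$, but $q_n$ does not converge to zero in $C([0,\tau];H^s)$.
\end{prop}

\begin{proof}
With $\chi$ as above, let $Q_n(x):=\chi(nx)\log n$ and $q_n(0):=Q_n'$. For $-1\leq s<-\frac12$, we have $\|q_n(0)\|_{H^s}\lesssim n^{s+\frac12}\log n\to0$. Smaller $s$ follow by embedding.

Fix a real $\kappa>0$ and let $z_n:=\mu_2/\mu_1$. This function is real, $|z_n|<1$, and
\begin{equation}\label{A:Riccati}
z_n'=q_n-2\kappa z_n-q_nz_n^2,\qquad\p_tz_n=B_{21}+(B_{22}-B_{11})z_n-B_{12}z_n^2.
\end{equation}
At time zero, the positive function $y:=e^{-2Q_n}\frac{1+z_n}{1-z_n}$ solves $y'=\kappa(e^{-2Q_n}-e^{2Q_n}y^2)$. For $|x|\leq\frac1{2n}$, this gives $y'\leq\kappa(1-n^2y^2)$, and so $y(\frac1{2n})\leq\frac1n\coth\kappa$ by comparison. As $y'\leq\kappa$ everywhere, $y(\frac1n)\to0$. Thus
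\begin{equation}\label{A:z0}
z_n(0,x)\to-e^{-2\kappa x}\qtq{for all}x>0.
\end{equation}

Suppose that $q_n\to0$ in $C([0,\tau];H^s)$. We use Kato's identity \cite{Kato},
\begin{equation}\label{A:Kato}
\frac d{dt}\int\zeta q^2\,dx+3\int\zeta'\bigl[(q')^2+q^4\bigr]\,dx=\int\zeta'''q^2\,dx,
\end{equation}
with $\zeta(x):=\int_{-\infty}^x\psi^6$, where $\psi\geq0$ is a bump function supported in $(1,8)$. For such $\zeta$, we have $\int\zeta q_n(0)^2=0$ and $|\zeta'''|\lesssim\psi^3$. The right-hand side of \eqref{A:Kato} is therefore at most $\int\zeta'q^4+O(1)$.

Choosing $\psi=1$ on $[2,7]$, we deduce that $q_n$ is bounded in $L^2([0,\tau];H^1([2,7]))$. By interpolation, $q_n\to0$ in $L^2([0,\tau]\times[3,6])$. Now apply \eqref{A:Kato} again, with $\psi$ supported in $(3,6)$ and equal to one on $[4,5]$. This gives
\begin{equation}\label{A:vanish}
\int_0^\tau\!\int_4^5\bigl[(q_n')^2+q_n^4\bigr]\,dx\,dt\to0.
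\end{equation}

Let $\varphi\in C_c^\infty((4,5))$ be non-negative with integral one, and put $I_n(t):=\int\varphi z_n\,dx$. For $m=3$, the entries of $B+4\kappa^3\sigma$ are linear combinations of $q$, $q'$, $q''$, $q^2$, $qq'$, and $q^3$. We integrate the second equation in \eqref{A:Riccati} against $\varphi$. In the terms containing $q_n''$, we integrate by parts once and use $|z_n'|\lesssim_\kappa1+|q_n|$. By \eqref{A:vanish}, we obtain
\[
\tfrac d{dt}I_n-8\kappa^3I_n\to0\qtq{in}L^1([0,\tau]).
\]
Since $|I_n(\tau)|\leq1$, it follows that $\limsup|I_n(0)|\leq e^{-8\kappa^3\tau}$. On the other hand, \eqref{A:z0} gives $\liminf|I_n(0)|\geq e^{-10\kappa}$. For large $\kappa$, these bounds are incompatible.
\end{proof}

\end{document}
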